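\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\id{\operatorname{id}}
\newcommand\co{\operatorname{co}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Ss{\mathcal S}
\newcommand\M{\mathcal M}
\newcommand\Zz{\mathcal Z}
\newcommand\Hh{\mathfrak H}
\newcommand\qq{/\!\!/}
\newcommand\la{\triangleright}
\newcommand\ra{\triangleleft}
\newcommand\ct{\mathbin{\square}}

\begin{document}

\title{Jordan-H\"older theorem for arbitrary Hopf algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

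\begin{abstract}
We prove that the composition factors of a Hopf algebra over a field do not
depend on the composition series. Nothing is assumed about the dimension, the
antipode or flatness. The main step is to show that every Hopf algebra is
faithfully flat over each of its normal Hopf subalgebras and faithfully coflat
over each of its normal quotients, so that normal Hopf subalgebras correspond
bijectively to normal Hopf ideals. It follows that the Noether isomorphism
theorems, the butterfly lemma, and the Schreier and Jordan-H\"older theorems
for lower and upper series hold for all Hopf algebras as well.
\end{abstract}

\maketitle

\section{Introduction}

The Jordan-H\"older theorem of group theory is not restricted to finite groups.
Whenever a group has a composition series, the factors of that series are
determined by the group. The purpose of this paper is to prove the same
statement, in the same generality, for Hopf algebras.

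Let $H$ be a Hopf algebra over a field $k$. A Hopf subalgebra $A$ is
\emph{normal} if both adjoint actions of $H$ preserve it. In that case
$H\qq A = H/HA^+$ is a Hopf algebra. We call $H$ \emph{simple} if $H \neq k$
and its only normal Hopf subalgebras are $k$ and $H$. The following definition
was introduced, in finite dimension, by Andruskiewitsch and M\"uller \cite{AM}.

\begin{definition}\label{def-cs}
\emph{Composition series} are the finite sequences of simple Hopf algebras
produced by the following rules.

$\bullet$ The empty sequence is a composition series of $k$. If $H$ is simple,
the sequence with the single term $H$ is a composition series of $H$.

$\bullet$ If $k \subsetneq A \subsetneq H$ is a normal Hopf subalgebra, a
composition series of $A$ followed by a composition series of $H\qq A$ is a
composition series of $H$.
\end{definition}

Answering a question of Andruskiewitsch \cite[Question 2.1]{andrus}, Natale
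proved that the composition series of a finite dimensional Hopf algebra is
unique up to order and isomorphism \cite[Theorem 1.2]{natale}. She obtained
parallel results for lower and upper series. Chirvasitu, Hoche and Kasprzak
\cite{CHK} later proved isomorphism, refinement and Jordan-H\"older theorems in
the cosemisimple setting. The cocommutative case is covered by \cite{GSV, NS}.
The commutative case is that of affine group schemes; see \cite{forsman} for a
recent treatment. Our main result removes all such restrictions.

\begin{theorem}\label{jh} \emph{(Jordan-H\"older theorem.)}
Let $H$ be any Hopf algebra over $k$, and suppose that it has a composition
series $\Hh_1, \dots, \Hh_n$. Then the following hold:

(i) For every normal Hopf subalgebra $B$ of $H$, there are composition series
of $B$ and of $H\qq B$ whose terms, taken together, are $\Hh_1, \dots, \Hh_n$
up to order and isomorphism.

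(ii) If $\Hh'_1, \dots, \Hh'_m$ is another composition series of $H$, then
$m = n$ and there is a permutation $\sigma$ with $\Hh_i \cong \Hh'_{\sigma(i)}$
for all $i$.
\end{theorem}

The difficulty in infinite dimension is flatness. The correspondence between
normal Hopf subalgebras and normal Hopf ideals \cite{schneider, takeuchi94},
the basic theory of exact sequences \cite{AD, schneider} and the isomorphism
theorems of \cite[Section 3]{natale} all carry hypotheses of faithful flatness
or coflatness. Faithful flatness of $H$ over a Hopf subalgebra $A$ is known
when $H$ is commutative or cocommutative \cite{takeuchi72}, has cocommutative
coradical \cite{masuoka}, is finite dimensional \cite{NZ} or is cosemisimple
\cite{chirvasitu}. It is also known when $A$ is finite dimensional and normal
\cite{schneider}, semiprime Noetherian of finite global dimension, or
commutative and geometrically reduced \cite{skryabin-f}; see also
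\cite[Proposition 3.12]{AG}. In general it is false \cite{schauenburg}, even
when the antipodes are bijective and $A$ is finite dimensional
\cite[Theorem 0.1]{skryabin-f}. We show that normality alone is enough.

\begin{theorem}\label{flat}
Let $H$ be any Hopf algebra over $k$. Then the following hold:

(i) If $A$ is a normal Hopf subalgebra and $\pi: H \to H\qq A$ is the
projection, then $H$ is left and right faithfully flat over $A$, it is left and
right faithfully coflat over $H\qq A$, and $A = {}^{\co\pi}H = H^{\co\pi}$.

(ii) Every normal Hopf ideal of $H$ equals $HA^+$ for a unique normal Hopf
subalgebra $A$.
\end{theorem}

To our knowledge neither part was known, even for Hopf algebras with bijective
antipode.

The proof starts from the following observation. If $A$ is normal and $v$ is
the matrix of a finite dimensional comodule, then conjugation by $v$ is an
automorphism of $E \otimes A$, for a suitable finite dimensional algebra $E$.
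Automorphisms preserve centers and nilpotent ideals. This forces the
obstructions to flatness to come from the Hopf center of $A$, where commutative
algebra applies. Part (ii) rests on a second automorphism of the same kind.

The paper is organized as follows. Section \ref{s-prelim} fixes the notation
and recalls two theorems of Takeuchi. Section \ref{s-simple} contains a result
on simple comodules, which is used in Section \ref{s-flat} to prove both parts
of Theorem \ref{flat}. The isomorphism theorems are derived in Section
\ref{s-iso}, and Theorem \ref{jh} in Section \ref{s-cs}. Lower and upper series
are treated in Section \ref{s-series}. The last three sections follow the
classical pattern of group theory, as adapted to Hopf algebras in \cite{natale}.

Throughout, $\otimes$, $\Hom$ and $\End$ are taken over $k$. The antipode $\Ss$
is not assumed to be injective or surjective. The center of an algebra $R$ is
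denoted by $Z(R)$.

\section{Preliminaries}\label{s-prelim}

\subsection{Normal Hopf subalgebras and normal Hopf algebra maps}
We write the adjoint actions as
$$h \la a = h_{(1)}a\Ss(h_{(2)}), \qquad a \ra h = \Ss(h_{(1)})ah_{(2)}.$$
Let $\pi: H \to \overline H$ be a surjective Hopf algebra map with kernel $I$.
Both $\pi$ and $I$ are called \emph{normal} if the maps
$$\tau_l(h) = h_{(1)}\Ss(h_{(3)}) \otimes \pi(h_{(2)}), \qquad
\tau_r(h) = \pi(h_{(2)}) \otimes \Ss(h_{(1)})h_{(3)}$$
vanish on $I$. For any $\pi$, the space
${}^{\co\pi}H = \{h: \pi(h_{(1)}) \otimes h_{(2)} = 1 \otimes h\}$ is a right
coideal subalgebra stable under $\ra$. Likewise
$H^{\co\pi} = \{h: h_{(1)} \otimes \pi(h_{(2)}) = h \otimes 1\}$ is a left
coideal subalgebra stable under $\la$, and
$\Ss({}^{\co\pi}H) \subseteq H^{\co\pi}$.

The words \emph{by symmetry} will mean: by passing to $H^{\mathrm{op,cop}}$.
This is a Hopf algebra with the same antipode, and it has the same normal Hopf
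subalgebras and ideals as $H$. The passage interchanges left and right.

The next lemma is standard; see \cite{schneider}.

\begin{lemma}\label{basic}
(i) If $A$ is a normal Hopf subalgebra, then $HA^+ = A^+H$ is a normal Hopf
ideal.

(ii) If $\pi$ is normal, then ${}^{\co\pi}H = H^{\co\pi}$ is a normal Hopf
subalgebra.
\end{lemma}

\begin{proof}
For (i), use $ha = (h_{(1)} \la a)h_{(2)}$ and $ah = h_{(1)}(a \ra h_{(2)})$,
and then $\tau_l(ha) = \epsilon(a)\tau_l(h)$ and
$\tau_r(ah) = \epsilon(a)\tau_r(h)$. For (ii), let $a \in {}^{\co\pi}H$. As
$\tau_l$ factors through $\pi$, we get
$a_{(1)} \otimes \pi(a_{(2)}) = \tau_l(a_{(1)})(a_{(2)} \otimes 1) = a \otimes 1$.
The other inclusion follows by symmetry.
\end{proof}

\subsection{Faithful flatness and coflatness}
Comodules are right comodules unless otherwise stated, and $V$, $W$, $X$ always
denote finite dimensional $H$-comodules. For a Hopf subalgebra $A$, let
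$\M^H_A$ be the category of right $A$-modules $M$ with an $H$-coaction such
that $ma \mapsto m_{(0)}a_{(1)} \otimes m_{(1)}a_{(2)}$. It contains $H$, $H/A$
and every $V \otimes A$. Each of its objects is the directed union of the
images of morphisms from objects $V \otimes A$.

We shall use the following results of Takeuchi \cite[Theorems 1 and
2]{takeuchi79}. They do not require a bijective antipode; see also
\cite[Section 1]{skryabin-t}.

\begin{theorem}\label{tak}
Let $\pi: H \to \overline H$ be a surjective Hopf algebra map.

(i) Suppose that $\ker \pi = HA^+$, where $A$ is a Hopf subalgebra over which
$H$ is left faithfully flat. Then $H$ is left faithfully coflat over
$\overline H$, $A = {}^{\co\pi}H$, and $M \mapsto M/MA^+$ is an equivalence
from $\M^H_A$ to the category of $\overline H$-comodules.

(ii) If $H$ is right faithfully coflat over $\overline H$, then $H$ is right
faithfully flat over ${}^{\co\pi}H$. \qed
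\end{theorem}

\begin{lemma}\label{saturation}
Let $\pi: H \to \overline H$ be a surjective Hopf algebra map such that $H$ is
left coflat over $\overline H$, and let $A$ be a Hopf subalgebra. Then
$$\{h \in H: \pi(h_{(1)}) \otimes h_{(2)} \in \pi(A) \otimes H\}
= A \cdot {}^{\co\pi}H.$$
\end{lemma}

\begin{proof}
The inclusion $\supseteq$ is clear. Let $h$ lie in the left hand side. By
coflatness, $\pi(h_{(1)}) \otimes h_{(2)} \in \pi(A) \ct_{\overline H} H$ lifts
to an element $\sum a^i \otimes h^i$ of $A \ct_{\overline H} H$. The cotensor
relation gives
$\sum a^i_{(1)} \otimes \Ss(a^i_{(2)})h^i \in A \otimes {}^{\co\pi}H$.
Multiplying the two factors we obtain $\sum \epsilon(a^i)h^i = h$.
\end{proof}

\subsection{Matrices of comodules}\label{matrices}
Fix a basis of $V$, with matrix units $e_{ij} \in \End V$. The coaction is
$x \mapsto v(x \otimes 1)$, where
$v = \sum e_{ij} \otimes v_{ij} \in \End V \otimes H$ is the \emph{matrix} of
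$V$. It satisfies $(\id \otimes \Delta)v = v_{[12]}v_{[13]}$, where brackets
indicate tensor positions, and $v^{-1} = (\id \otimes \Ss)v$. Every element of
$H$ is a linear combination of the entries of some such matrix. The matrix of
$W$ will be called $w$.

We view $\Hom(W,V) \otimes H$ as the space of right $H$-linear maps
$W \otimes H \to V \otimes H$, and we abbreviate $f \otimes 1$ to $f$ and
$\id \otimes h$ to $h$. For all $V$ and $W$ we have a bijection
$$\theta: \Hom(W,V) \otimes H \to \Hom(W,V) \otimes H, \qquad
\theta(x) = v^{-1}xw,$$
and these bijections are compatible with composition. For $f \in \Hom(W,V)$ and
$h \in H$, put
\begin{align*}
\lambda(f) &= v^{-1}fw, & \beta(h) &= v^{-1}hv = \sum e_{ij} \otimes h \ra v_{ij},\\
\rho(f) &= vfw^{-1}, & \alpha(h) &= vhv^{-1} = \sum e_{ij} \otimes v_{ij} \la h.
\end{align*}
The comodule to which $\alpha$ and $\beta$ refer will be clear from the
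context. We have
\begin{equation}\label{cop}
\begin{aligned}
(\id \otimes \Delta)\lambda(f) &= v_{[13]}^{-1}\,\lambda(f)_{[12]}\,w_{[13]},\\
(\id \otimes \Delta)\beta(h) &=
v_{[13]}^{-1}\,\beta(h_{(1)})_{[12]}\,(h_{(2)})_{[3]}\,v_{[13]}.
\end{aligned}
\end{equation}
Thus $\lambda(f) = f_{(0)} \otimes f_{(-1)}$ defines a left coaction on
$\Hom(W,V)$. Similarly, $\rho$ is a right coaction. The map $f$ is colinear if
and only if $\lambda(f) = f$.

Define linear endomorphisms of $\Hom(W,V) \otimes H$ by
$\Phi(f \otimes h) = \rho(f)h$ and $\Psi(f \otimes h) = f\beta(h)$. Then
$\Psi = \theta\Phi$, and both maps are bijective, with
\begin{equation}\label{inverses}
\Phi^{-1}(f \otimes h) = (\id \otimes \Ss)(\rho(f))\,h, \qquad
\Psi^{-1}(f \otimes h) = \sum fe_{ij} \otimes h \ra \Ss(w_{ij}).
\end{equation}

Let $x \mapsto x^t$ denote transposition of matrices. It is an anti-isomorphism
$M_n(H) \to M_n(H^{\mathrm{op}})$, and $v^t$ is the matrix of a comodule over
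$H^{\mathrm{op,cop}}$. Under this correspondence, symmetry interchanges
$\theta$ with $\theta^{-1}$, $\lambda$ with $\rho$, and $\beta$ with $\alpha$.

\section{Algebras normalized by a simple comodule}\label{s-simple}

The next result is of Clifford type. It is in the spirit of Block's theorem on
differentiably simple rings \cite{block} and of Skryabin's work on simple
comodule algebras \cite{skryabin-p}, neither of which is used in the proof.

\begin{proposition}\label{clifford}
Assume that $k$ is algebraically closed. Let $A$ be a subalgebra of $H$ stable
under both adjoint actions, let $V$ be a simple comodule, and let $E$ be a
subalgebra of $\End V$ such that $\theta(E \otimes A) = E \otimes A$. If
$Z(E) = k$, then $E$ is a simple algebra.
\end{proposition}

\begin{proof}
Write $E = E_s \oplus J$, where $J$ is the radical and $E_s$ is a semisimple
subalgebra. Consider the ideal $K = \theta^{-1}(J \otimes A)$ of $E \otimes A$.

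\emph{Step 1. The maps $\Phi^{-1}$ and $\Psi^{-1}$ preserve $E \otimes A$.}
As $\Psi^{-1} = \Phi^{-1}\theta^{-1}$, they have the same image on
$E \otimes A$. By \eqref{inverses}, this image lies in $E \otimes H$, because
$\rho(E) \subseteq E \otimes H$. It also lies in $\End V \otimes A$, because
$A$ is stable under $\ra$.

\emph{Step 2. Conjugation by the matrix of $V^*$ is an automorphism of
$E^t \otimes A$.} This matrix is $v^* = ((\id \otimes \Ss)v)^t$. Let
$\theta^*(x) = (v^*)^{-1}xv^*$. Comparing entries with \eqref{inverses}, we
find
\begin{equation}\label{dual}
\theta^*(e^t) = \Phi^{-1}(e \otimes 1)^t, \qquad
\theta^*(a) = \Psi^{-1}(\id \otimes a)^t, \qquad e \in E,\ a \in A.
\end{equation}
By Step 1, $\theta^*$ maps $E^t \otimes A$ into itself. By symmetry, so does
its inverse.

\emph{Step 3. $E \otimes A = E_s \otimes A + K$.} Let $\mathfrak p$ be a
maximal two-sided ideal of $A$. By Step 2, $\theta^*(J^t \otimes A)$ is a
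nilpotent ideal of $E^t \otimes A$. So it vanishes in
$E^t/J^t \otimes A/\mathfrak p$, which is a finite product of simple rings. By
\eqref{dual}, this means that
$$\Phi^{-1}(J \otimes 1) \subseteq J \otimes A + E \otimes \mathfrak p.$$
Applying $\Phi$, we get
$J \otimes 1 \subseteq \rho(J)A + E \otimes \mathfrak p \subseteq K + E \otimes \mathfrak p$.
Hence the $A$-bimodule $M = (E \otimes A)/(E_s \otimes A + K)$ satisfies
$M = M\mathfrak p$ for every $\mathfrak p$.

Now $M$ is generated by finitely many elements that commute with $A$. Suppose
that $M \neq 0$, choose a minimal such generating set, and factor out all of
its elements but one. We obtain a quotient bimodule $A/\mathfrak a$, with
$\mathfrak a$ a proper two-sided ideal. Then $M \neq M\mathfrak p$ for
$\mathfrak p \supseteq \mathfrak a$, a contradiction. So $M = 0$.

\emph{Step 4. $E$ embeds in $(E \otimes A)/K$.} The kernel of the natural map
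is the ideal $N = \{e \in E: \lambda(e) \in J \otimes A\}$. The counit axiom
gives $N \subseteq J$, and coassociativity gives
$\lambda(N) \subseteq N \otimes H$. The space $V_0 = \{x \in V: Nx = 0\}$ is
nonzero, as $N$ is nilpotent. It is a subcomodule, since
$ev(x \otimes 1) = v\lambda(e)(x \otimes 1) = 0$ for $e \in N$ and
$x \in V_0$. Therefore $V_0 = V$ and $N = 0$.

Finally, let $c \in E$ commute with $E_s$. By Step 3 its image in
$(E \otimes A)/K$ is central, so $c \in Z(E) = k$ by Step 4. In particular
$Z(E_s) = k$, and $E_s$ is a full matrix algebra. Then $E$ is the tensor
product of $E_s$ and its centralizer, which is $k$. Hence $E = E_s$.
\end{proof}

\section{Faithful flatness and coflatness in the normal case}\label{s-flat}

Until Subsection \ref{ss-ideals}, $A$ denotes a normal Hopf subalgebra of $H$.

\subsection{Morphisms of Hopf modules and the Hopf center}
Put
$$E(W,V) = \{f \in \Hom(W,V): \lambda(f) \in \Hom(W,V) \otimes A\},
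\qquad E_V = E(V,V).$$
These spaces are closed under composition, and $E_V$ is an algebra.

\begin{lemma}\label{auto}
(i) The morphisms $W \otimes A \to V \otimes A$ in $\M^H_A$ are the maps
$\lambda(f)$, with $f \in E(W,V)$.

(ii) $\theta(E(W,V) \otimes A) = E(W,V) \otimes A$.
\end{lemma}

\begin{proof}
(i). An $A$-linear map $\phi \in \Hom(W,V) \otimes A$ is colinear if and only
if $v_{[13]}(\id \otimes \Delta)(\phi) = \phi_{[12]}w_{[13]}$. Applying
$\epsilon$ in the second position gives $\phi = \lambda(f)$, where
$f = (\id \otimes \epsilon)\phi$. The converse follows from \eqref{cop}.

(ii). The space $E(W,V)$ is a corner of $E_{V \oplus W}$, cut out by colinear
projections. So we may assume that $W = V$. Put $E = E_V$. An element
$x \in \End V \otimes A$ lies in $E \otimes A$ if and only if
$v_{[13]}^{-1}x_{[12]}v_{[13]} \in \End V \otimes A \otimes A$. By \eqref{cop},
this holds for $x = \lambda(f)$ with $f \in E$. For $a \in A$, normality gives
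$\beta(a) \in \End V \otimes A$, and \eqref{cop} gives
$$v_{[13]}^{-1}\,\beta(a)_{[12]}\,v_{[13]} =
(\id \otimes \Delta)(\beta(a_{(1)}))\;\beta(\Ss(a_{(2)}))_{[13]}
\in \End V \otimes A \otimes A.$$
Hence $\theta(E \otimes A) \subseteq E \otimes A$. By symmetry,
$\theta^{-1}(E' \otimes A) \subseteq E' \otimes A$, where
$E' = \{f: \rho(f) \in \End V \otimes A\}$.

It remains to see that $E = E'$. Every $f \in \End V$ satisfies
$f = \theta^{-1}\lambda(f) = \alpha(f_{(-1)})\rho(f_{(0)})$. Therefore
$$\rho(f) = \alpha(\Ss(f_{(-2)}))\,\alpha(f_{(-1)})\,\rho(f_{(0)})
= \alpha(\Ss(f_{(-1)}))\,f_{(0)}.$$
For $f \in E$, the right hand side lies in $\End V \otimes A$ by normality.
Thus $E \subseteq E'$, and $E' \subseteq E$ by symmetry.
\end{proof}

The \emph{Hopf center} $\Zz(A)$ is the largest central Hopf subalgebra of $A$
\cite[Section 2]{notes}. We recall its construction in the next proof.

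\begin{lemma}\label{center}
$\Zz(A)$ contains every subcoalgebra of $A$ that lies in $Z(A)$, and it is a
normal Hopf subalgebra of $H$.
\end{lemma}

\begin{proof}
Let $\Zz = \{a \in A: \Delta(a) \in Z(A) \otimes A\}$. This is a subalgebra of
$Z(A)$ containing every central subcoalgebra. If $a \in \Zz$ and $b \in A$,
then $\Delta(a)$ commutes with $A \otimes 1$ and with $\Delta(A)$, hence with
$1 \otimes b = (\Ss(b_{(1)}) \otimes 1)\Delta(b_{(2)})$. From this and symmetry
we get a second description,
$\Zz = \{a \in A: \Delta(a) \in A \otimes Z(A)\}$. The two descriptions give
$\Delta(\Zz) \subseteq (\Zz \otimes A) \cap (A \otimes \Zz) = \Zz \otimes \Zz$.
The inverse of a matrix with central entries has central entries, so
$\Ss(\Zz)$ is a central subcoalgebra. Hence $\Zz$ is a Hopf subalgebra, and
$\Zz = \Zz(A)$.

By Lemma \ref{auto}, $\theta$ and $\theta^{-1}$ preserve the center
$Z(E_V) \otimes Z(A)$ of $E_V \otimes A$, for every $V$. Thus $Z(A)$ is stable
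under both adjoint actions of $H$. For $a \in \Zz$ and $h \in H$ we have
$a \ra h \in A$ and
$$\Delta(a \ra h) = (a_{(1)} \ra h_{(2)}) \otimes \Ss(h_{(1)})a_{(2)}h_{(3)}
\in Z(A) \otimes H.$$
So $a \ra h \in \Zz$. By symmetry, $h \la a \in \Zz$.
\end{proof}

\subsection{The commutative case}
Let $m$ be a nonzero coinvariant element of an object $M$ of $\M^H_A$. Then
$mA \cong A$. Indeed, $ma = 0$ implies $ma_{(1)} \otimes a_{(2)} = 0$, and
hence $m \otimes a = ma_{(1)}\Ss(a_{(2)}) \otimes a_{(3)} = 0$.

\begin{lemma}\label{criterion}
Suppose that $MA^+$ contains no nonzero coinvariant element, for every $M$ in
$\M^H_A$. Then the cokernel of every morphism $W \otimes A \to V \otimes A$ in
$\M^H_A$ is projective over $A$, and every object of $\M^H_A$ is flat over $A$.
\end{lemma}

\begin{proof}
Let $[W,V]$ be the space $\Hom(W,V) \otimes A$ with the action
$x \cdot a = x\beta(a)$ and the coaction
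$x \mapsto v_{[13]}(\id \otimes \Delta)(x)w_{[13]}^{-1}$. The action is well
defined because $A$ is normal, and \eqref{cop} shows that $[W,V]$ is an object
of $\M^H_A$. The coactions are compatible with composition. By the formula for
$\Psi^{-1}$ in \eqref{inverses},
\begin{equation}\label{aug}
\Hom(W,V) \otimes A^+ \subseteq [W,V] \cdot A^+.
\end{equation}

Let $\phi = \lambda(f)$, with $f \in E(W,V)$. Then $\phi$ is a coinvariant
element of $[W,V]$, and $\beta(a)\phi = v^{-1}afw = \phi\beta(a)$ for all
$a \in A$. Therefore
$$\mu: [V,W] \to [W,V], \qquad \mu(x) = \phi x \phi,$$
is a morphism in $\M^H_A$. Let $M$ be its cokernel, and let $m \in M$ be the
class of $\phi$. Choose a linear map $g: V \to W$ with $fgf = f$. Then
$\phi - \phi g\phi$ is killed by $\id \otimes \epsilon$, so $m \in MA^+$ by
\eqref{aug}. The hypothesis gives $m = 0$, that is, $\phi = \phi x\phi$ for
some $x \in \Hom(V,W) \otimes A$. So the image of $\phi$ is the image of the
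idempotent $\phi x$, and the cokernel of $\phi$ is projective.

Every quotient of $V \otimes A$ in $\M^H_A$ is a directed colimit of such
cokernels, hence is flat. Every object is a directed union of such quotients.
\end{proof}

When $A$ is commutative and $k$ has characteristic zero, the conclusion of the
next proposition holds without normality \cite{AG, skryabin-f}. In positive
characteristic normality cannot be omitted \cite[Theorem 0.1]{skryabin-f}.

\begin{proposition}\label{commutative}
If $A$ is commutative, then every object of $\M^H_A$ is flat over $A$.
\end{proposition}

\begin{proof}
We check the hypothesis of Lemma \ref{criterion}. Suppose that $m \in MA^+$ is
coinvariant and nonzero. The map $M \to M \otimes_A H$,
$x \mapsto x_{(0)} \otimes \Ss(x_{(1)})$, vanishes on $MA^+$. So
$m \otimes 1 = 0$ in $M \otimes_A H$. Since $A$ is commutative, it is the
directed union of Hopf subalgebras that are finitely generated as algebras.
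Hence $m \otimes 1 = 0$ in $M \otimes_B H$ for one such $B$.

A finitely generated commutative Hopf algebra has finite injective dimension
over itself; this is a special case of \cite[Theorem 0.1]{WZ}. So the
localization $Q$ of $B$ at a minimal prime is a Gorenstein local ring of
dimension zero, and therefore self-injective. As $mB \cong B$, there is a
$B$-linear map $M \to Q$ sending $m$ to $1$. It follows that $1 \otimes 1 = 0$
in $Q \otimes_B H$. But $Q$ is flat over $B$, so $Q = Q \otimes_B B$ embeds in
$Q \otimes_B H$. This is a contradiction.
\end{proof}

\subsection{The case of trivial Hopf center}

\begin{lemma}\label{rigid}
Suppose that $\Zz(A) = k$. Let $U = E(W,V)$, and let $t$ be an endomorphism of
the $(E_V, E_W)$-bimodule $U$. Then $t \otimes \id$ commutes with $\theta$ on
$U \otimes A$.
\end{lemma}

\begin{proof}
Let $T \subseteq \End U$ be the algebra of bimodule endomorphisms. The
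endomorphisms of the $(E_V \otimes A, E_W \otimes A)$-bimodule $U \otimes A$
form the algebra $T \otimes Z(A)$. By Lemma \ref{auto}, $\theta$ is a bijection
of $U \otimes A$ that is semilinear with respect to automorphisms of
$E_V \otimes A$ and $E_W \otimes A$. Hence
$$\delta(t) = \theta^{-1}(t \otimes \id)\theta \in T \otimes Z(A).$$
Let $u \in \End U \otimes A$ be the matrix of the comodule $(U, \rho)$. For
$f \in U$ we have $\delta(t)\rho(f) = \rho(t(f))$. This says that
$\delta(t)u = ut$, that is, $\delta(t) = utu^{-1}$. Thus $\delta$ is the
restriction to $T$ of the right coaction on $\End U$. So $(T, \delta)$ is a
comodule whose matrix has entries in $Z(A)$. These entries span a subcoalgebra,
so they lie in $\Zz(A) = k$. Hence $\delta(t) = t \otimes 1$.
\end{proof}

\begin{proposition}\label{centerless}
Assume that $k$ is algebraically closed and $\Zz(A) = k$. Then every object of
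$\M^H_A$ is flat over $A$.
\end{proposition}

\begin{proof}
Let $V$ be a simple comodule. Multiplication by an element $z \in Z(E_V)$ is a
bimodule endomorphism of $E_V$, so $\lambda(z) = z$ by Lemma \ref{rigid}. Thus
$z$ is colinear, and therefore a scalar. By Lemma \ref{auto} and Proposition
\ref{clifford}, $E_V$ is a full matrix algebra.

Let $p \in E_V$ be a primitive idempotent. We claim that
$P = \lambda(p)(V \otimes A)$ is a simple object of $\M^H_A$. Let
$0 \neq M \subseteq P$ be a subobject, and choose a simple subcomodule
$W \subseteq M$. The action of $A$ gives a nonzero morphism
$W \otimes A \to V \otimes A$ with image in $M$. By Lemma \ref{auto} it equals
$\lambda(f)$, where $0 \neq f = pf \in E(W,V)$.

Put $U' = E_VfE_W$. Since $pE_Vp = kp$, we have $pU' = fE_W$. As $E_V$ and
$E_W$ are full matrix algebras, the bimodule $E(W,V)$ is semisimple, and $U'$
is the image of a bimodule endomorphism. By Lemma \ref{rigid},
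$\theta(U' \otimes A) = U' \otimes A$. In particular
$\rho(U') \subseteq U' \otimes A$. The identity $vg = \rho(g)w$, for
$g \in U'$, now shows that $U'W$ is a subcomodule of $V$. It is nonzero, so
$U'W = V$. Consequently
\begin{align*}
P &= \lambda(p)(U' \otimes A)(W \otimes A)
= \lambda(p)\,\theta(U' \otimes A)(W \otimes A)\\
&= \lambda(f)\,\theta(E_W \otimes A)(W \otimes A)
= \lambda(f)(W \otimes A) \subseteq M.
\end{align*}
This proves the claim.

Thus $V \otimes A$ is a finite direct sum of simple objects, each projective
over $A$. It follows that every $X \otimes A$ has finite length in $\M^H_A$,
with composition factors that are projective over $A$. The same is then true of
its quotients, so these are projective over $A$. Every object is a directed
union of such quotients.
\end{proof}

\subsection{The general case}
If every object of $\M^H_A$ is flat over $A$, then $H$ and $H/A$ are flat, and
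so $H$ is right faithfully flat over $A$. The hypotheses of Propositions
\ref{commutative} and \ref{centerless} are symmetric. Under either of them,
$H$ is therefore left and right faithfully flat over $A$.

\begin{proof}[Proof of Theorem \ref{flat} (i)]
By Theorem \ref{tak} (i) and symmetry, it is enough to show that $H$ is right
faithfully flat over $A$. This property descends along field extensions, so we
assume that $k$ is algebraically closed.

Call a Hopf ideal $I \subseteq HA^+$ \emph{admissible} if $H$ is left and right
faithfully coflat over $H/I$ and ${}^{\co H/I}H \subseteq A$. The zero ideal is
admissible.

Let $I$ be the union of a chain $(I_s)$ of admissible ideals. Then
${}^{\co H/I}H = \bigcup_s {}^{\co H/I_s}H \subseteq A$. A short exact sequence
of finite dimensional $H/I$-comodules is given by a block triangular matrix
over $H/I$. Lift it to a block triangular matrix over $H$. The finitely many
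comodule identities hold modulo $I_s$ for all large $s$, so the sequence comes
from an exact sequence of $H/I_s$-comodules. For each of its terms $N$,
$$N \ct_{H/I} H = \bigcup_s N \ct_{H/I_s} H$$
inside $N \otimes H$. Hence $-\ct_{H/I} H$ is exact on finite dimensional
comodules and kills none of the nonzero ones. It commutes with directed unions,
so it is faithfully exact. The other side follows by symmetry. Thus $I$ is
admissible.

By Zorn's lemma there is a maximal admissible ideal $I$. Let
$\pi: H \to H' = H/I$ be the projection. Then $A' = \pi(A)$ is normal in $H'$.
Suppose that $A' \neq k$. Put $D = \Zz(A')$ if $\Zz(A') \neq k$, and $D = A'$
otherwise. By Lemma \ref{center}, $D \neq k$ is normal in $H'$. By Proposition
\ref{commutative} or \ref{centerless}, $H'$ is left and right faithfully flat
over $D$. By Theorem \ref{tak} (i) and symmetry, $H'$ is left and right
faithfully coflat over $H'' = H' \qq D$, and ${}^{\co H''}H' = D$.

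Since $-\ct_{H''}H = (-\ct_{H''}H')\ct_{H'}H$, and likewise on the other side,
$H$ is left and right faithfully coflat over $H''$. If
$h \in {}^{\co H''}H$, then
$\pi(h_{(1)}) \otimes h_{(2)} \in D \otimes H \subseteq \pi(A) \otimes H$. By
Lemma \ref{saturation}, $h \in A \cdot {}^{\co\pi}H = A$. Finally, the kernel
of $H \to H''$ lies in $HA^+$, because $D \subseteq \pi(A)$. This kernel is
therefore admissible and strictly larger than $I$, a contradiction.

Hence $A' = k$. It follows that $I = HA^+$ and ${}^{\co\pi}H = A$. By Theorem
\ref{tak} (ii), $H$ is right faithfully flat over $A$.
\end{proof}

\begin{corollary}\label{projective}
Every object of $\M^H_A$ is projective over $A$. In particular, $H$ is
projective as a left and as a right $A$-module.
\end{corollary}

\begin{proof}
By Theorem \ref{tak} (i), the functor $M \mapsto M/MA^+$ is an equivalence. It
takes an inclusion $A \cong mA \subseteq M$ to an injective map, so Lemma
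\ref{criterion} applies. Moreover $V \otimes A$ has finite length. Each of its
quotients is therefore the cokernel of a morphism
$W \otimes A \to V \otimes A$, and so is projective. An arbitrary object is the
union of a continuous well-ordered chain of subobjects whose factors are such
quotients, so it is projective too. The statement on left modules follows by
symmetry.
\end{proof}

\subsection{Normal Hopf ideals}\label{ss-ideals}
Let $\pi: H \to \overline H$ be a normal surjection with kernel $I$. For a
comodule $V$, let
$$R_V = \{(\id \otimes \xi\pi)v: \xi \in \overline H^*\}$$
be the image of the algebra $\overline H^*$ in $\End V$. By linear algebra, a
linear map $\psi: H \to Y$ vanishes on $I$ if and only if
$(\id \otimes \psi)v \in R_V \otimes Y$ for all $V$. We use this freely in the
next proof.

\begin{lemma}\label{auto2}
The space $B = \{y \in H: y \ra I = 0\}$ is a subalgebra of $H$ stable under
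both adjoint actions, and $\theta(R_V \otimes B) = R_V \otimes B$ for all $V$.
\end{lemma}

\begin{proof}
As $I$ is a coideal and a left ideal, $B$ is a subalgebra stable under $\ra$.
Similarly, $B' = \{y \in H: I \la y = 0\}$ is a subalgebra stable under $\la$.

Let $\tau'(h) = \pi(\Ss(h_{(2)})) \otimes \Ss(h_{(1)})h_{(3)}$. Like $\tau_r$,
this map vanishes on $I$. For $x, h \in H$ we compute in
$\overline H \otimes H$:
\begin{align*}
\tau_r(xh_{(1)})\,\tau'(h_{(2)})
&= \pi(x_{(2)}h_{(2)}\Ss(h_{(5)})) \otimes
\Ss(h_{(1)})\Ss(x_{(1)})x_{(3)}h_{(3)}\Ss(h_{(4)})h_{(6)}\\
&= \pi(x_{(2)}) \otimes (\Ss(x_{(1)})x_{(3)}) \ra h.
\end{align*}
For $h \in I$ the left hand side is zero, because $I$ is a Hopf ideal. Hence
$\tau_r(H) \subseteq \overline H \otimes B$.

Put $R = R_V$, and let $r = (\id \otimes \xi\pi)v \in R$. Then
$\lambda(r) = (\id \otimes \psi)v$, where $\psi = (\xi \otimes \id)\tau_r$. The
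map $\psi$ vanishes on $I$ and takes values in $B$, so
$\lambda(R) \subseteq R \otimes B$. Also $\beta(B) \subseteq R \otimes B$, by
the definition of $B$. Thus $\theta(R \otimes B) \subseteq R \otimes B$. By
symmetry, $\theta^{-1}(R \otimes B') \subseteq R \otimes B'$. It remains to
prove that $B = B'$.

Let $y \in B$. The map $h \mapsto y \ra \Ss(h)$ vanishes on $I$, so
$\Psi^{-1}(\id \otimes y) \in R \otimes B$ by \eqref{inverses}. Therefore
$$\alpha(y) = \theta^{-1}(\id \otimes y) = \Phi\Psi^{-1}(\id \otimes y)
\in \rho(R)B \subseteq R \otimes H.$$
Since this holds for all $V$, we get $I \la y = 0$. Thus $B \subseteq B'$, and
$B' \subseteq B$ by symmetry.
\end{proof}

\begin{proposition}\label{trivial-kernel}
If ${}^{\co\pi}H = k$, then $\pi$ is an isomorphism.
\end{proposition}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $f: W \to V$ be
$\overline H$-colinear, so that $(\id \otimes \pi)\lambda(f) = f \otimes 1$.
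Applying $\pi$ in the second position of \eqref{cop}, we see that the entries
of $\lambda(f)$ lie in ${}^{\co\pi}H = k$. Hence $f$ is $H$-colinear.

Let $V$ be simple. By what we have just shown, the centralizer of $R_V$ in
$\End V$ is $k$. In particular $Z(R_V) = k$. By Lemma \ref{auto2} and
Proposition \ref{clifford}, $R_V$ is a simple algebra. Having trivial
centralizer, it equals $\End V$. So $V$ is simple over $\overline H$.

Next we show that every $\overline H$-subcomodule $N$ of an $H$-comodule $X$ is
an $H$-subcomodule. Suppose that $N \neq 0$, and let $N_0 \subseteq N$ be a
simple $\overline H$-subcomodule. A composition series of $X$ over $H$ is also
one over $\overline H$. So $N_0$ is the image of an $\overline H$-colinear map
$V \to X$, for some simple $H$-comodule $V$. This map is $H$-colinear, so $N_0$
is an $H$-subcomodule. We conclude by induction on $\dim X$, applied to
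$N/N_0 \subseteq X/N_0$.

Let $C$ be a finite dimensional subcoalgebra of $H$. Take for $X$ the left
regular $C^*$-module, regarded as an $H$-comodule. The image of
$\overline H^* \to C^*$ is an $\overline H$-subcomodule of $X$, hence a left
ideal of $C^*$, and it contains the unit. So $\overline H^* \to C^*$ is
surjective, and $\pi$ is injective on $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flat} (ii)]
Uniqueness follows from part (i). By Lemma \ref{basic}, $A = {}^{\co\pi}H$ is a
normal Hopf subalgebra, and $\pi$ factors through a normal surjection
$\pi': H' = H\qq A \to \overline H$. Let $A' = {}^{\co\pi'}H'$. Applying
$\epsilon \otimes \id$ identifies $A' \ct_{H'} H$ with ${}^{\co\pi}H = A$. By
part (i), it also identifies $k \ct_{H'} H$ with $A$, and $-\ct_{H'}H$ is
faithfully exact. Hence $A' = k$. By Proposition \ref{trivial-kernel}, $\pi'$
is an isomorphism, that is, $I = HA^+$.
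\end{proof}

\section{Isomorphism theorems for Hopf algebras}\label{s-iso}

For a normal Hopf subalgebra $B$, we denote by $\pi_B: H \to H\qq B$ the
projection. The results of this section extend those of
\cite[Section 3]{natale} on normal Hopf subalgebras, which assume faithful
(co)flatness or finite dimension.

\subsection{First isomorphism theorem}
We begin by restating Theorem \ref{flat}.

\begin{theorem}\label{first}
A normal surjective Hopf algebra map $\pi: H \to \overline H$ induces an
isomorphism $H\qq\, {}^{\co\pi}H \cong \overline H$. \qed
\end{theorem}

\subsection{Second isomorphism theorem}
Let $A$ and $B$ be Hopf subalgebras of $H$. We say that $A$ \emph{normalizes}
$B$ if $B$ is stable under both adjoint actions of $A$. In that case the
identities $ab = (a_{(1)} \la b)a_{(2)}$ and $ba = a_{(1)}(b \ra a_{(2)})$ show
that $AB = BA$ is a Hopf subalgebra. Clearly $B$ is normal in $AB$, and
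$A \cap B$ is normal in $A$.

\begin{theorem}\label{second}
(i) If $B$ is normal in $H$, then $\pi_B$ induces an isomorphism
$A \qq (A \cap B) \cong \pi_B(A)$, for every Hopf subalgebra $A$.

(ii) If $A$ normalizes $B$, then $A \qq (A \cap B) \cong AB \qq B$.
\end{theorem}

\begin{proof}
The surjection $A \to \pi_B(A)$ is normal, because its maps $\tau_l$ and
$\tau_r$ are restrictions of those of $\pi_B$. Its coinvariants are
$A \cap {}^{\co\pi_B}H$, which is $A \cap B$ by Theorem \ref{flat} (i). Now (i)
follows from Theorem \ref{first}. Part (ii) is part (i) for the Hopf algebra
$AB$.
\end{proof}

\subsection{Third isomorphism theorem}

\begin{theorem}\label{third}
Let $B$ be a normal Hopf subalgebra of $H$.

(i) A Hopf subalgebra $A \supseteq B$ is determined by
$\pi_B(A) \cong A \qq B$.

(ii) If $A \supseteq B$ is normal in $H$, then $A \qq B$ is normal in
$H \qq B$, and $(H \qq B) \qq (A \qq B) \cong H \qq A$.
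\end{theorem}

\begin{proof}
The isomorphism in (i) is given by Theorem \ref{second}. By Theorem \ref{flat}
(i) and Lemma \ref{saturation}, $A$ is the set of all $h \in H$ with
$\pi_B(h_{(1)}) \otimes h_{(2)} \in \pi_B(A) \otimes H$. Part (ii) holds
because $\pi_B(HA^+) = (H \qq B)\pi_B(A)^+$.
\end{proof}

\subsection{Zassenhaus' butterfly lemma}
The dimension count of \cite{natale} is replaced here by a modular law.

\begin{lemma}\label{modular}
Let $N$ be a normal Hopf subalgebra of $H$, and let $C' \subseteq C$ be Hopf
subalgebras. Then $NC' \cap C = (N \cap C)C'$.
\end{lemma}

\begin{proof}
Both sides are Hopf subalgebras of $C$ containing $N \cap C$. Both lie between
$C'$ and $NC'$, so they have the same image under $\pi_N$. By Theorem
\ref{second} (i), they have the same image in $C \qq (N \cap C)$. They are
equal by Theorem \ref{third} (i).
\end{proof}

\begin{theorem}\label{butterfly}
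Let $A$, $B$ be Hopf subalgebras of $H$, and let $A' \subseteq A$,
$B' \subseteq B$ be normal Hopf subalgebras. Then $A'(A \cap B')$ is normal in
$A'(A \cap B)$, $B'(A' \cap B)$ is normal in $B'(A \cap B)$, and
$$A'(A \cap B) \qq A'(A \cap B') \cong B'(A \cap B) \qq B'(A' \cap B).$$
\end{theorem}

\begin{proof}
Put $C = A \cap B$ and $L = A'(A \cap B')$. The Hopf subalgebra $L$ contains
$A'$ and is normalized by $C$. So it is normal in $A'C = CL$. Lemma
\ref{modular}, applied in $A$, gives $L \cap C = (A' \cap B)(A \cap B')$. By
Theorem \ref{second} (ii),
$$A'C \qq L \cong C \qq (A' \cap B)(A \cap B').$$
The right hand side is unchanged when $(A, A')$ and $(B, B')$ are interchanged.
\end{proof}

\section{Composition series of Hopf algebras}\label{s-cs}

Note that the second rule of Definition \ref{def-cs} remains valid for $A = k$
and $A = H$. By Theorem \ref{flat} (i), $H \qq A = k$ only if $A = H$. Only $k$
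has the empty composition series.

\begin{proof}[Proof of Theorem \ref{jh}]
We prove both parts by induction on $n$. They are clear if $H = k$ or $H$ is
simple. Otherwise the given series consists of a series of a normal Hopf
subalgebra $k \subsetneq A \subsetneq H$, followed by a series of $H \qq A$.
Both have length less than $n$.

(i). The Hopf subalgebra $A \cap B$ is normal in $A$, and $\pi_A(B)$ is normal
in $H \qq A$. By induction, the four Hopf algebras
$$A \cap B, \qquad A \qq (A \cap B), \qquad \pi_A(B), \qquad
(H \qq A) \qq \pi_A(B)$$
have composition series whose terms together are $\Hh_1, \dots, \Hh_n$, up to
order and isomorphism. By Theorem \ref{second},
$\pi_A(B) \cong B \qq (A \cap B)$. So the first and third series combine into a
composition series of $B$. By the same theorem,
$A \qq (A \cap B) \cong \pi_B(A)$, which is normal in $H \qq B$. Moreover
$$(H \qq A) \qq \pi_A(B) \cong H/(HA^+ + HB^+) \cong (H \qq B) \qq \pi_B(A).$$
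So the second and fourth series combine into a composition series of
$H \qq B$.

(ii). The series $\Hh'_1, \dots, \Hh'_m$ consists of a series of a normal Hopf
subalgebra $k \subsetneq B \subsetneq H$, followed by a series of $H \qq B$.
Part (i) provides series of $B$ and of $H \qq B$ whose terms together are
$\Hh_1, \dots, \Hh_n$. Both are nonempty, so both have length less than $n$. By
induction, they agree up to order and isomorphism with the two parts of
$\Hh'_1, \dots, \Hh'_m$.
\end{proof}

We say that $H$ has \emph{finite length} if it has a composition series. Its
\emph{length} and its \emph{composition factors} are then well defined.

\begin{corollary}\label{additive}
Let $A$ be a normal Hopf subalgebra of $H$. Then $H$ has finite length if and
only if $A$ and $H \qq A$ do. In that case the length of $H$ is the sum of
their lengths. \qed
\end{corollary}

\begin{example}
As with groups, a composition series need not exist. The group algebra
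$k\mathbb Z$ has none, since it is not simple and each of its nontrivial Hopf
subalgebras is isomorphic to $k\mathbb Z$.
\end{example}

\begin{example}
Let $\mathfrak g$ be a simple complex Lie algebra, and let
$U_\varepsilon(\mathfrak g)$ be Lusztig's quantum enveloping algebra at a root
of unity, as in \cite[Example 3.8]{natale}. Its Frobenius-Lusztig kernel
$\mathfrak u$ is a finite dimensional normal Hopf subalgebra, and the quotient
is the simple Hopf algebra $U(\mathfrak g)$. So $U_\varepsilon(\mathfrak g)$
has finite length. Each of its composition series consists of $U(\mathfrak g)$
and the composition factors of $\mathfrak u$.
\end{example}

\section{Upper and lower composition series}\label{s-series}

We use the notions of \cite[Section 5]{natale}, now for an arbitrary Hopf
algebra $H$.

\begin{definition}
A \emph{lower subnormal series} is a chain of Hopf subalgebras
$H = A_0 \supseteq \dots \supseteq A_n = k$ with $A_{i+1}$ normal in $A_i$. Its
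\emph{factors} are the Hopf algebras $A_i \qq A_{i+1}$.

An \emph{upper subnormal series} is a chain of Hopf ideals
$0 = I_0 \subseteq \dots \subseteq I_n = H^+$ such that each projection
$H/I_i \to H/I_{i+1}$ is normal. Its \emph{factors} are the Hopf algebras of
coinvariants of these projections.

Two series are \emph{equivalent} if they have the same factors up to order and
isomorphism. A \emph{lower} or \emph{upper composition series} is a series
without repeated terms that cannot be refined to a longer one without repeated
terms.
\end{definition}

In finite dimension, results on upper series follow from those on lower series
by duality. In general they need a separate argument, which we give now.

Let $I \subseteq I'$ be Hopf ideals such that $H/I \to H/I'$ is normal, with
coinvariants $P$. For a Hopf ideal $K$ of $H$, let $I[K]$ be the preimage in
$H$ of the ideal of $H/I$ generated by the kernel of $P \to H/(I+K)$. It is a
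Hopf ideal, it increases with $K$, and $I \subseteq I[K] \subseteq I + K$.
Clearly $I[0] = I$. By Theorem \ref{first}, $I[H^+] = I'$.

\begin{lemma}\label{cobutterfly}
Let $J \subseteq J'$ be Hopf ideals such that $H/J \to H/J'$ is normal, with
coinvariants $Q$. Let $\overline P$ and $\overline Q$ be the images of $P$ and
$Q$ in $C = H/(I+J)$. Then $H/I[J] \to H/I[J']$ is normal, and its Hopf algebra
of coinvariants is isomorphic to $\overline P \cap \overline Q$.
\end{lemma}

\begin{proof}
Put $L = H/I[J]$. The image $P_1$ of $P$ in $L$ is normal, and the projection
$L \to C$ maps it isomorphically onto $\overline P$. Let $D \subseteq P_1$
correspond to $\overline P \cap \overline Q$. As $P_1$ is normal in $L$ and
$\overline P \cap \overline Q$ is normal in $C$, the Hopf subalgebra $D$ is
normal in $L$.

By Theorem \ref{first}, $H/(I+J') = C \qq \overline Q$. By Theorem \ref{second}
(i), the kernel of $\overline P \to C \qq \overline Q$ is
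$\overline P(\overline P \cap \overline Q)^+$. Hence $H/I[J'] = L \qq D$. The
claim follows from Lemma \ref{basic} and Theorem \ref{flat} (i).
\end{proof}

\begin{theorem}\label{schreier} \emph{(Schreier's refinement theorem.)}
In any Hopf algebra, two lower subnormal series have equivalent refinements,
and so do two upper subnormal series.
\end{theorem}

\begin{proof}
Let $(A_i)$ and $(B_j)$ be lower series. Between $A_i$ and $A_{i+1}$ insert the
terms $A_{i+1}(A_i \cap B_j)$, for all $j$. Between $B_j$ and $B_{j+1}$ insert
the terms $B_{j+1}(A_i \cap B_j)$, for all $i$. By Theorem \ref{butterfly}, we
obtain lower subnormal series whose factors with index $(i,j)$ are isomorphic.

Let $(I_i)$ and $(J_j)$ be upper series, with factors $P_i$ and $Q_j$. Between
$I_i$ and $I_{i+1}$ insert the terms $I_i[J_j]$. Between $J_j$ and $J_{j+1}$
insert the terms $J_j[I_i]$. By Lemma \ref{cobutterfly}, we obtain upper
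subnormal series. In each of them, the factor with index $(i,j)$ is isomorphic
to the intersection of the images of $P_i$ and $Q_j$ in $H/(I_i + J_j)$.
\end{proof}

\begin{theorem}\label{jh-series} \emph{(Jordan-H\"older theorem for lower and
upper series.)} In any Hopf algebra, two lower composition series are
equivalent, and so are two upper composition series.
\end{theorem}

\begin{proof}
By Theorem \ref{flat}, a factor of a subnormal series equals $k$ exactly when
the two corresponding terms coincide. A refinement of a composition series can
only repeat terms, so it only adds factors equal to $k$. The result now follows
from Theorem \ref{schreier}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{notes} N. Andruskiewitsch, \emph{Notes on extensions of Hopf
algebras}, Canad. J. Math. \textbf{48} (1996), 3--42.

\bibitem{andrus} N. Andruskiewitsch, \emph{About finite dimensional Hopf
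algebras}, Contemp. Math. \textbf{294} (2002), 1--57.

\bibitem{AD} N. Andruskiewitsch and J. Devoto, \emph{Extensions of Hopf
algebras}, St. Petersburg Math. J. \textbf{7} (1996), 17--52.

\bibitem{AM} N. Andruskiewitsch and M. M\"uller, \emph{Examples of extensions
of Hopf algebras}, arXiv:1503.07344.

\bibitem{AG} S. Arkhipov and D. Gaitsgory, \emph{Another realization of the
category of modules over the small quantum group}, Adv. Math. \textbf{173}
(2003), 114--143.

\bibitem{block} R. E. Block, \emph{Determination of the differentiably simple
rings with a minimal ideal}, Ann. of Math. \textbf{90} (1969), 433--459.

\bibitem{chirvasitu} A. Chirvasitu, \emph{Cosemisimple Hopf algebras are
faithfully flat over Hopf subalgebras}, Algebra Number Theory \textbf{8}
(2014), 1179--1199.

\bibitem{CHK} A. Chirvasitu, S. O. Hoche and P. Kasprzak, \emph{Fundamental
isomorphism theorems for quantum groups}, arXiv:1610.04105.

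\bibitem{forsman} D. Forsman, \emph{On the semi-abelianness of affine group
schemes}, arXiv:2602.21060.

\bibitem{GSV} M. Gran, F. Sterck and J. Vercruysse, \emph{A semi-abelian
extension of a theorem by Takeuchi}, arXiv:1808.04998.

\bibitem{masuoka} A. Masuoka, \emph{On Hopf algebras with cocommutative
coradicals}, J. Algebra \textbf{144} (1991), 451--466.

\bibitem{natale} S. Natale, \emph{Jordan-H\"older theorem for finite
dimensional Hopf algebras}, Proc. Amer. Math. Soc. \textbf{143} (2015),
5195--5211; arXiv:1407.0931.

\bibitem{NS} O. Ngaha Ngaha and F. Sterck, \emph{The Zassenhaus lemma in
star-regular categories}, arXiv:1811.05876.

\bibitem{NZ} W. D. Nichols and M. B. Zoeller, \emph{A Hopf algebra freeness
theorem}, Amer. J. Math. \textbf{111} (1989), 381--385.

\bibitem{schauenburg} P. Schauenburg, \emph{Faithful flatness over Hopf
subalgebras: counterexamples}, in: Interactions between ring theory and
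representations of algebras, Lecture Notes in Pure and Appl. Math.
\textbf{210}, Dekker, 2000, 331--344.

\bibitem{schneider} H.-J. Schneider, \emph{Some remarks on exact sequences of
quantum groups}, Comm. Algebra \textbf{21} (1993), 3337--3357.

\bibitem{skryabin-p} S. Skryabin, \emph{Projectivity and freeness over comodule
algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007), 2597--2623.

\bibitem{skryabin-t} S. Skryabin, \emph{On Takeuchi's correspondence},
arXiv:2501.06045.

\bibitem{skryabin-f} S. Skryabin, \emph{Failure of flatness over
finite-dimensional Hopf subalgebras}, arXiv:2506.16292.

\bibitem{takeuchi72} M. Takeuchi, \emph{A correspondence between Hopf ideals
and sub-Hopf algebras}, Manuscripta Math. \textbf{7} (1972), 251--270.

\bibitem{takeuchi79} M. Takeuchi, \emph{Relative Hopf modules---equivalences
and freeness criteria}, J. Algebra \textbf{60} (1979), 452--471.

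\bibitem{takeuchi94} M. Takeuchi, \emph{Quotient spaces for Hopf algebras},
Comm. Algebra \textbf{22} (1994), 2503--2523.

\bibitem{WZ} Q.-S. Wu and J. J. Zhang, \emph{Noetherian PI Hopf algebras are
Gorenstein}, Trans. Amer. Math. Soc. \textbf{355} (2003), 1043--1066.

\end{thebibliography}

\end{document}
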